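\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\PP{\mathbb{P}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\FF{\mathbb{F}}
\def\EE{\mathbb{E}}
\def\OO{\mathcal{O}}
\def\H{\mathrm{H}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Num}{Num}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\divi}{div}

\begin{document}

\title{Picard lattices of surfaces and edge lengths of polytopes}
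\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Hodge index theorem, the N\'eron--Severi lattice of a smooth projective surface has signature $(1,n-1)$. We study two forms of the converse problem:
\begin{enumerate}[(1)]
\item Which integral lattices of this signature are N\'eron--Severi lattices of complex surfaces?
\item Which are N\'eron--Severi lattices of surfaces over $\overline{\FF}_p$?
\end{enumerate}
The answer to the first question is all of them. The surface can be taken to be simply connected, with ample canonical class, and defined over any given field that is not algebraic over a finite field. Over $\overline{\FF}_p$, we realize every such lattice whose reduction modulo $2$ has even corank, and the Tate conjecture implies that no others occur. Both results come from encoding the lattice in the edge lengths of a three-dimensional lattice polytope.
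\end{abstract}

\maketitle

\section{Introduction}

The signature of the intersection form on the curves of an algebraic surface was determined by Hodge, Segre, and Bronowski in the 1930s. This paper is about the arithmetic of the form, on which their theorem is silent.

A \emph{lattice} is a free abelian group of finite rank with a nondegenerate symmetric bilinear form with values in $\ZZ$. A lattice of rank $n\ge 1$ is \emph{hyperbolic} if its signature is $(1,n-1)$. For a smooth projective surface $S$ over an algebraically closed field, the \emph{N\'eron--Severi lattice} $\Num(S)$ is the group of divisors modulo numerical equivalence. The Hodge index theorem says that $\Num(S)$ is hyperbolic.

\begin{question}\label{q:complex}
Which hyperbolic lattices are isometric to $\Num(S)$ for a smooth complex projective surface $S$?
\end{question}

\begin{question}\label{q:finite}
Which hyperbolic lattices are isometric to $\Num(S)$ for a smooth projective surface $S$ over $\overline{\FF}_p$?
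\end{question}

The best known partial answer to Question~\ref{q:complex} comes from K3 surfaces. Using the surjectivity of the period map and Nikulin's embedding theorems \cite{Nikulin}, Morrison showed that every even hyperbolic lattice of rank at most $11$ occurs \cite[Corollary 2.9, Remark 2.11]{Morrison}. This method cannot reach odd lattices or lattices of rank greater than $20$. In arbitrary rank, Huang, Huh, Micha\l ek, B.~Wang, and S.~Wang showed that every rational symmetric $n\times n$ matrix with at most one positive eigenvalue is the intersection matrix of $\QQ$-divisors on a surface of Picard number $n+3$ \cite[Section 6]{HHMWW}. There one allows both denominators and additional classes. The usual way to clear denominators, passing to a finite cover, multiplies the form by the degree of the cover. To our knowledge, both questions have remained open outside special families of lattices.

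We answer Question~\ref{q:complex} in the following form.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be a hyperbolic lattice, and let $k$ be a field that is not algebraic over a finite field. There is a smooth projective surface $S$ over $k$ with isometries
\[
\Lambda\simeq \Pic(S)\simeq \Pic(S_{\overline k})\simeq\Num(S_{\overline k}).
\]
Given $h\in\Lambda$ with $h^2>0$, we may moreover require that $S_{\overline k}$ is simply connected and that $K_S$ and $h$ are ample.
\end{theorem}

In particular, every hyperbolic lattice is the Picard lattice of a complex surface defined over $\QQ$. The answer to Question~\ref{q:finite} involves one more invariant. The \emph{$2$-corank} of $\Lambda$ is the dimension of the radical of the induced bilinear form on $\Lambda/2\Lambda$.

\begin{theorem}\label{thm:finite}
Let $\Lambda$ be a hyperbolic lattice, and let $p$ be any prime.
\begin{enumerate}[(1)]\itemsep 5pt
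\item If the $2$-corank of $\Lambda$ is even, then the conclusions of Theorem~\ref{thm:main} hold for $k=\overline{\FF}_p$.
\item If $\Lambda\simeq\Num(S)$ for a smooth projective surface $S$ over $\overline{\FF}_p$ that satisfies the Tate conjecture for divisors, then the $2$-corank of $\Lambda$ is even.
\end{enumerate}
\end{theorem}

The first part is unconditional. It applies, for example, to every hyperbolic lattice of odd determinant. The second part extends Swinnerton-Dyer's observation that the Tate conjecture forces K3 surfaces over $\overline{\FF}_p$ to have even Picard number \cite[Chapter 17]{Huybrechts}.

Both theorems rest on a statement about polytopes. Let $P\subseteq\RR^3$ be a three-dimensional lattice polytope. Write $\mathcal F$ for its set of facets, and $v_F$ for the primitive inner normal of $F\in\mathcal F$.

\begin{definition}\label{def:present}
We say that $P$ \emph{presents} a lattice $\Lambda$ if there are vectors $d_F\in\Lambda$, for $F\in\mathcal F$, with the following properties.
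\begin{enumerate}[(1)]\itemsep 5pt
\item The maps $m\mapsto(\langle m,v_F\rangle)_F$ and $(a_F)_F\mapsto\sum_F a_Fd_F$ form an exact sequence
\[
0\longrightarrow\ZZ^3\longrightarrow\ZZ^{\mathcal F}\longrightarrow\Lambda\longrightarrow0.
\]
\item For $F\ne G$, the product $d_F\cdot d_G$ is the lattice length of $F\cap G$ if this is an edge, and is zero otherwise.
\end{enumerate}
\end{definition}

\begin{definition}
An edge $F\cap G$ of $P$ is \emph{unimodular} if the cross product $v_F\times v_G$ is primitive. We say that $P$ is \emph{admissible} if all its edges are unimodular and it has a vertex with the following property: exactly three facets meet there, their normals form a basis of $\ZZ^3$, and the three edges have lattice length at least $120$.\footnote{The number $120$ is the number of moments used in Section~\ref{sec:monodromy}. It is not optimal.}
\end{definition}

\begin{theorem}\label{thm:polytope}
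Every hyperbolic lattice is presented by an admissible polytope.
\end{theorem}

The surfaces in Theorems~\ref{thm:main} and~\ref{thm:finite} are hypersurfaces with Newton polytope $P$ in the toric threefold of $P$. The threefold is allowed to be very singular at its torus-fixed points, which the surfaces avoid. This is what makes small intersection numbers possible on large surfaces. For example, if $\alpha$ and $\beta$ are coprime, a general surface of degree $d\alpha\beta$ in $\PP(1,1,\alpha,\beta)$ is smooth, and $\OO(1)$ has self-intersection $d$ on it however large $\alpha$ and $\beta$ are.

The technique of prescribing intersection numbers on a surface by first realizing them as mixed volumes of lattice polytopes is used in \cite[Sections 2 and 5]{HHMWW}. When the edges are unimodular, the form in Definition~\ref{def:present} is the Hessian of the volume of $P$ in its support numbers, as one sees from \cite{Izmestiev}. Over $\RR$, Lov\'asz showed how to recover a polytope from a suitable matrix supported on a $3$-connected planar graph \cite{Lovasz}. Our task is to find such a matrix for a given lattice, and to make the polytope unimodular along its edges.

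In Section~\ref{sec:surfaces}, we show that a lattice presented by $P$ is a primitive sublattice of the Picard group of the hypersurfaces. In Section~\ref{sec:polytopes}, we prove Theorem~\ref{thm:polytope}. In Section~\ref{sec:realizable}, we exclude further divisor classes by computing monodromy. Noether--Lefschetz theorems for toric and other singular threefolds are proved in \cite{BG,Ji,RS} under additional positivity hypotheses. Since our polytopes have short edges and we need finite fields, we argue instead by Katz's method of moments \cite{Katz}.

\subsection*{Notations}
Surfaces are geometrically connected. Simple connectivity refers to the \'etale fundamental group; over $\CC$ it also holds for the topological one. The area of a lattice polygon is normalized so that a unimodular triangle has area $1$. We use \cite{CLS} for toric varieties.

\section{Polytopes and divisor classes}\label{sec:surfaces}

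Throughout this section, $P$ is an admissible polytope that presents a lattice $\Lambda$ of rank $n$. Thus $P$ has $n+3$ facets. After an integral affine change of coordinates, $P$ contains $120\Delta$, where $\Delta$ is the standard simplex.

Let $X$ be the toric scheme over $\ZZ$ defined by $P$, with torus $T$ and boundary divisors $X_F$. It carries an ample and globally generated line bundle $\OO(H)$, whose sections have the basis $\chi^m$ for $m\in P\cap\ZZ^3$. Let $X^\circ$ be the complement of the torus-fixed points. Since the edges of $P$ are unimodular, $X^\circ$ is smooth over $\ZZ$ and its boundary has simple normal crossings. Over any field, we have
\begin{equation}\label{eq:vanishing}
\H^i(X,\OO)=0\ \text{ for $i>0$},\qquad \H^i(X,\OO(-jH))=0\ \text{ for $i<3$ and $j>0$}.
\end{equation}
See \cite[Theorems 9.2.3 and 9.2.7]{CLS}, whose proofs are combinatorial and do not depend on the field.

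Let $W$ be the affine space over $\ZZ$ of Laurent polynomials supported on $P$, and let $S_f\subseteq X$ be the zero scheme of $f$. Let $W^\circ\subseteq W$ be the locus where $S_f$ avoids the fixed points and is transverse to all other orbits. It is open, because its complement is the image of a closed subset of $X\times W$.

The lattice points of each face of $P$ affinely generate the lattice of its affine span. This is clear for edges, and holds for polygons and for $P$ because they contain unimodular simplices. The monomials therefore embed each orbit in a projective space, and Bertini's theorem shows that $W^\circ$ has nonempty fiber in every characteristic. The surfaces $S_f$ form a smooth projective family
\[
\pi:\mathcal S\longrightarrow W^\circ .
\]

Fix a geometric point $f$ of $W^\circ$, and put $S=S_f$ and $D_F=S\cap X_F$. The surface $S$ and the smooth curves $D_F$ are connected, being ample divisors on normal projective varieties of dimension at least two. The divisor $D=\sum_F D_F$ has simple normal crossings, and its complement $S\cap T$ is affine. By \eqref{eq:vanishing}, we have $\H^1(S,\OO_S)=0$. Hence $\Pic(S)$ is finitely generated and is unchanged by extensions of algebraically closed fields.

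\begin{proposition}\label{prop:primitive}
The surface $S$ is simply connected. The assignment $d_F\mapsto[D_F]$ defines an isometric embedding $\Lambda\to\Pic(S)$ with torsion-free cokernel.
\end{proposition}

We use the Lefschetz theorem for quasi-projective varieties \cite[Part II, Section 1.2]{GM}:
\begin{quote}
\emph{Let $Y$ be a smooth connected complex variety with a morphism to a projective space that has finite fibers. If $Z$ is the preimage of a general hyperplane, then $\pi_i(Y,Z)=0$ for $i<\dim Y$.}
\end{quote}

\begin{proof}
The map is well defined because $\divi\chi^m=\sum_F\langle m,v_F\rangle D_F$. For $F\ne G$, the number $D_F\cdot D_G$ is the degree of $H$ on the toric curve of the edge $F\cap G$, or zero if there is no such edge. It is thus equal to $d_F\cdot d_G$. The matrix $(D_F\cdot D_G-d_F\cdot d_G)$ is therefore diagonal. It annihilates $(\langle m,v_F\rangle)_F$ for every $m$, so it is zero. The map is thus isometric, and it is injective since $\Lambda$ is nondegenerate.

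Suppose for the moment that $f$ is a general complex point. The normals $v_F$ generate $\ZZ^3$, so $X^\circ(\CC)$ is simply connected \cite[Theorem 12.1.10]{CLS}, and $\Pic(X^\circ_\CC)=\Lambda$ by Definition~\ref{def:present}. By the Lefschetz theorem, $S$ is simply connected, and for each prime $\ell$ the second map in
\[
\Lambda/\ell\Lambda\longrightarrow \H^2(X^\circ_\CC,\mu_\ell)\longrightarrow \H^2(S,\mu_\ell)
\]
is injective. The first is injective by the Kummer sequence.

Now let $f$ be arbitrary. Specialization of fundamental groups \cite[Expos\'e X]{SGA1} shows that $S$ is simply connected. Let $\ell$ be a prime different from the characteristic. Since $R^2\pi_*\mu_\ell$ is locally constant on the connected scheme $W^\circ[1/\ell]$, the map $\Lambda/\ell\Lambda\to\H^2(S,\mu_\ell)$ is injective. If $L\in\Pic(S)$ and $\ell L\in\Lambda$, it follows that $\ell L=\ell\lambda$ for some $\lambda\in\Lambda$. As $\Pic(S)[\ell]=\H^1(S,\mu_\ell)=0$, we get $L=\lambda$.

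It remains to exclude $p$-torsion in the cokernel when the ground field $k$ has characteristic $p$. Transversality gives an exact sequence
\[
0\longrightarrow\OO_S(-H)\longrightarrow\Omega^1_{X^\circ}(\log)|_S\simeq\OO_S^{\oplus3}\longrightarrow\Omega^1_S(\log D)\longrightarrow0,
\]
and $\H^1(S,\OO_S(-H))=0$ by \eqref{eq:vanishing}. Hence every section of $\Omega^1_S(\log D)$ is the restriction of an invariant form $\omega_\mu$ on $T$, where $\mu\in k^3$. The residue of $\omega_\mu$ along $D_F$ is $\langle\mu,v_F\rangle$.

Suppose that $E$ is a divisor and $g$ is a rational function with $\divi g=\sum_Fa_FD_F-pE$. Then $\dlog g$ is a section of $\Omega^1_S(\log D)$ with residues $a_F$. Thus $\dlog g=\omega_\mu$, where $\langle\mu,v_F\rangle=a_F$ in $k$ for every $F$. Three of the $v_F$ form a basis of $\ZZ^3$, so $\mu$ is the reduction of some $m\in\ZZ^3$. Now $\dlog(g/\chi^m)=0$, so $g=\chi^mg_1^p$ for a rational function $g_1$, and
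\[
E=\sum_F\frac{a_F-\langle m,v_F\rangle}{p}\,D_F-\divi g_1 .
\]
The coefficients are integers, so $[E]\in\Lambda$.
\end{proof}

From now on, we view $\Lambda$ as a sublattice of $\Pic(S)$.

\begin{corollary}\label{cor:ample}
The following hold.
\begin{enumerate}[(1)]\itemsep 5pt
\item If $h\in\Lambda$ is a combination of the $d_F$ with positive real coefficients and $h\cdot d_F>0$ for all $F$, then $h$ is ample on $S$.
\item If $\area(F)>d_F\cdot\sum_Gd_G$ for all $F$, then $K_S$ is ample.
\end{enumerate}
\end{corollary}

\begin{proof}
Every curve on $S$ meets $D$, since $S\cap T$ is affine. In (1), therefore, $h$ is positive on every curve and $h^2>0$, and the Nakai--Moishezon criterion applies.

By adjunction, $K_S=H-\sum_GD_G$. Since $H\cdot D_F=\area(F)$, the assumption of (2) says that $K_S\cdot D_F>0$. Let $u=(2,2,2)$ be the barycenter of $8\Delta\subseteq P$, and let $\varphi_F$ be the lattice distance from $F$. The values of $\varphi_F$ at the vertices of $8\Delta$ are nonnegative, congruent modulo $8$, and not all equal. Thus $\varphi_F(u)\ge2$. The section $\chi^u$ gives $K_S\sim\sum_F(\varphi_F(u)-1)D_F$, and we conclude by (1).
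\end{proof}

\section{Hyperbolic lattices and three-dimensional polytopes}\label{sec:polytopes}

In this section, we prove the following more precise form of Theorem~\ref{thm:polytope}.

\begin{theorem}\label{thm:precise}
Let $\Lambda$ be a hyperbolic lattice, and let $h\in\Lambda$ satisfy $h^2>0$. Then $\Lambda$ is presented by an admissible polytope for which both assumptions of Corollary~\ref{cor:ample} hold.
\end{theorem}

Let $n$ be the rank of $\Lambda$. We need $n+3$ generators whose nonzero products form a planar graph. We take a path on $n+1$ vertices, together with two more vertices joined to everything.

\subsection{Chains}
Every symmetric integer matrix is congruent to a tridiagonal one \cite[Chapter IV]{Newman}. We need a version with control of signs and parities.

\begin{lemma}\label{lem:chain}
There are $c_0,c_1,\ldots,c_n\in\Lambda$ with the following properties.
\begin{enumerate}[(1)]\itemsep 5pt
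\item The vectors $c_1,\ldots,c_n$ form a basis of $\Lambda$, and $h\cdot c_i>0$ for $0\le i\le n$.
\item We have $c_i\cdot c_j=0$ for $|i-j|\ge2$, and $w_i:=c_{i-1}\cdot c_i>0$ for $1\le i\le n$.
\item In the relation $\sum_{i=0}^n x_ic_i=0$ with $x_0=1$, we have $x_i>0$ for $i<n$ and $x_n<0$.
\item No two consecutive $x_i$ are even.
\end{enumerate}
\end{lemma}

\begin{proof}
We construct the $c_k$ together with hyperbolic sublattices $\Lambda=\Lambda_0\supset\cdots\supset\Lambda_{n-1}$, where $\Lambda_k$ has rank $n-k$. The vector $c_k$ is chosen from a coset $C_k$ of $\Lambda_k$, starting with $C_0=\Lambda$. Write $\operatorname{pr}_k$ for the orthogonal projection onto $\Lambda_k\otimes\QQ$. Since $\Lambda_k$ contains a vector of positive square, $h$ is not orthogonal to $\Lambda_k$.

Suppose that $\Lambda_k$ and $C_k$ are given and $k\le n-2$. Let $\sigma_k$ be the largest power of $2$ dividing all products of elements of $\Lambda_k$. There is $u\in C_k$ with $u\cdot\Lambda_k\not\subseteq2\sigma_k\ZZ$: if one element of $C_k$ fails, add to it an element of $\Lambda_k$ with this property. The vectors of negative square form a nonempty open cone in $\Lambda_k\otimes\RR$, so there is $v\in\Lambda_k$ with $v^2<0$ and $h\cdot v>0$. For a large integer $t$, the vector $c_k=u+2tv$ satisfies
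\[
h\cdot c_k>0,\qquad \operatorname{pr}_k(c_k)^2<0,\qquad c_k\cdot\Lambda_k\not\subseteq2\sigma_k\ZZ.
\]
Let $w_{k+1}$ be the positive generator of $c_k\cdot\Lambda_k$, and set
\[
\Lambda_{k+1}=\{y\in\Lambda_k\mid y\cdot c_k=0\},\qquad C_{k+1}=\{y\in\Lambda_k\mid y\cdot c_k=w_{k+1}\}.
\]
The lattice $\Lambda_{k+1}$ is hyperbolic because $\operatorname{pr}_k(c_k)^2<0$.

At the last step, $\Lambda_{n-1}=\ZZ c_n$ for a vector with $c_n^2>0$ and $h\cdot c_n>0$. Take $c_{n-1}=u+tc_n$, where $u\in C_{n-1}$ and $t$ is so large that $h\cdot c_{n-1}>0$ and $c_{n-1}\cdot c_n>0$. Then $\operatorname{pr}_{n-1}(c_{n-1})^2>0$.

We have $\Lambda_k=\ZZ c_{k+1}\oplus\Lambda_{k+1}$ for $k\le n-2$, so $c_{k+1},\ldots,c_n$ is a basis of $\Lambda_k$. This gives (1) and (2).

For (3), let $0\le k\le n-1$ and consider
\[
r_k=\sum_{i\le k}x_ic_i=-\sum_{i>k}x_ic_i\in\Lambda_k.
\]
The vectors $c_i$ with $i<k$ are orthogonal to $\Lambda_k$, so $r_k=x_k\operatorname{pr}_k(c_k)$. Pairing with $c_k$ gives
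\[
-x_{k+1}w_{k+1}=x_k\operatorname{pr}_k(c_k)^2 .
\]
Thus $x_{k+1}$ has the sign of $x_k$ for $k\le n-2$, and the opposite sign for $k=n-1$.

For (4), suppose that $x_{k+1},x_{k+2}$ is the first pair of consecutive even terms. Then $0\le k\le n-2$ and $x_k$ is odd. Pairing the relation with $c_{k+1}$ gives
\[
w_{k+1}x_k+c_{k+1}^2x_{k+1}+w_{k+2}x_{k+2}=0.
\]
Since $c_{k+1},c_{k+2}\in\Lambda_k$, the last two terms are divisible by $2\sigma_k$. The first is not, by the choice of $c_k$. This is a contradiction.
\end{proof}

\subsection{The polytope of a chain}
Fix a chain as in Lemma~\ref{lem:chain}. Let $\alpha,\beta\in\ZZ^{n+1}$, and suppose that $a=\sum_i\alpha_ic_i$ and $b=\sum_i\beta_ic_i$ satisfy
\begin{equation}\label{eq:positive}
a\cdot b>0,\qquad a\cdot c_i>0,\qquad b\cdot c_i>0\qquad\text{for all $i$.}
\end{equation}
The normals of our polytope will be
\[
v_a=(0,1,0),\qquad v_b=(0,0,1),\qquad v_i=(x_i,-\alpha_i,-\beta_i)\quad\text{for $0\le i\le n$,}
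\]
and its vertices will be
\[
A_k=\sum_{i<k}(a\cdot c_i)(\beta_i,0,x_i),\qquad B_k=\sum_{i<k}(b\cdot c_i)(\alpha_i,x_i,0)\qquad\text{for $0\le k\le n+1$.}
\]
Note that $A_0=B_0=0$ and $A_{n+1}=B_{n+1}=(a\cdot b,0,0)$. Let $Z_k$ be the third coordinate of $A_k$, and let $Y_k$ be the second coordinate of $B_k$. By Lemma~\ref{lem:chain}(3),
\begin{equation}\label{eq:heights}
0<a\cdot c_0=Z_1<\cdots<Z_n,\qquad 0<b\cdot c_0=Y_1<\cdots<Y_n .
\end{equation}

For $\xi,\eta\in\ZZ^{n+1}$, put $\overline\xi=\sum_j\xi_jc_j$ and $\overline\eta=\sum_j\eta_jc_j$. Since the Gram matrix of the chain is tridiagonal, the following sum telescopes for $1\le k\le n$:
\[
\sum_{i<k}\Big(\xi_i(\overline\eta\cdot c_i)-\eta_i(\overline\xi\cdot c_i)\Big)=w_k(\xi_{k-1}\eta_k-\xi_k\eta_{k-1}).
\]
Applying this to the pairs $(x,\alpha)$, $(x,\beta)$, $(\alpha,\beta)$, and using $\overline x=0$, we get
\begin{gather}
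Z_k=w_k(x_{k-1}\alpha_k-x_k\alpha_{k-1}),\qquad Y_k=w_k(x_{k-1}\beta_k-x_k\beta_{k-1}),\label{eq:wronskian}\\
B_k-A_k=w_k\,v_{k-1}\times v_k.\label{eq:rung}
\end{gather}

\begin{proposition}\label{prop:wedge}
The convex hull $P$ of the points $A_k$ and $B_k$ is a simple three-dimensional lattice polytope. Its facets are $F_a,F_b,F_0,\ldots,F_n$, with inner normals $v_a,v_b,v_0,\ldots,v_n$. Its edges are listed below, each with its direction vector up to sign:
\[
\begin{array}{lll}
F_a\cap F_b=[A_0,A_{n+1}],&(a\cdot b)\,v_a\times v_b,&\\[2pt]
F_a\cap F_i=[A_i,A_{i+1}],&(a\cdot c_i)\,v_a\times v_i&\text{for $0\le i\le n$},\\[2pt]
F_b\cap F_i=[B_i,B_{i+1}],&(b\cdot c_i)\,v_b\times v_i&\text{for $0\le i\le n$},\\[2pt]
F_{i-1}\cap F_i=[A_i,B_i],&(c_{i-1}\cdot c_i)\,v_{i-1}\times v_i&\text{for $1\le i\le n$}.
\end{array}
\]
If all these cross products are primitive, then $P$ has unimodular edges and presents $\Lambda$, with the vectors $a,b,c_0,\ldots,c_n$.
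\end{proposition}

\begin{proof}
By \eqref{eq:heights}, $P$ is three-dimensional, and $v_a$ and $v_b$ are the inner normals of the facets $F_a=\operatorname{conv}(A_k)$ and $F_b=\operatorname{conv}(B_k)$.

Put $\varphi_i(m)=\langle m-A_i,v_i\rangle$. By the definitions and \eqref{eq:rung}, this function vanishes at $A_i,A_{i+1},B_i,B_{i+1}$. We claim that $\varphi_i(A_k)>0$ for $k\ne i,i+1$. Writing $\mu_j=\beta_j/x_j$, we have
\[
\varphi_i(A_{j+1})-\varphi_i(A_j)=(a\cdot c_j)\,x_ix_j(\mu_j-\mu_i).
\]
Moreover, \eqref{eq:heights} and \eqref{eq:wronskian} give $\mu_0<\cdots<\mu_{n-1}$ and $\mu_n<\mu_{n-1}$.

Suppose first that $i<n$. The increments are negative for $j<i$ and positive for $i<j<n$, which proves the claim for $k\le n$. For $k=n+1$, we have $\varphi_i(A_{n+1})=\varphi_i(A_0)+x_i(a\cdot b)>0$.

Suppose next that $i=n$. For $j<n$, the increment has the sign of $\mu_n-\mu_j$. This quantity decreases with $j$ and is negative for $j=n-1$. Thus the sequence $\varphi_n(A_0),\ldots,\varphi_n(A_n)$ first weakly increases and then strictly decreases. It starts at $-x_n(a\cdot b)>0$ and ends at $0$, so all its terms but the last are positive. This proves the claim.

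Exchanging $a$ and $b$ gives the same statement for $B_k$. Thus $\varphi_i$ defines a face $F_i=\operatorname{conv}(A_i,A_{i+1},B_i,B_{i+1})$. It is a facet, as it contains a segment in $F_a$ and a point outside the plane of $F_a$.

Each of the points $A_k$, $B_k$ lies on exactly three of the listed facets, and is their only common point. Any two of the three meet in one of the listed segments. Three facets through a vertex that pairwise share an edge are all the facets through that vertex. The lists of facets and edges are therefore complete. The direction vectors are read off from the definitions and \eqref{eq:rung}.

If the cross products are primitive, then so are the normals, and Definition~\ref{def:present}(2) holds. The relations among $a,b,c_0,\ldots,c_n$ have the basis
\[
\sum_ix_ic_i=0,\qquad a-\sum_i\alpha_ic_i=0,\qquad b-\sum_i\beta_ic_i=0.
\]
Their coefficients are the three coordinates of the normals, which gives Definition~\ref{def:present}(1).
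\end{proof}

\begin{example}
Let $\Lambda$ have an orthogonal basis $e_1,e_2$ with $e_1^2=1$ and $e_2^2=-3$. Take $(c_0,c_1,c_2)=(e_2,e_1-e_2,e_1)$, so that $x=(1,1,-1)$, and take $\alpha=(0,1,3)$ and $\beta=(0,2,5)$. Then $P$ is the convex hull of
\[
(0,0,0),\quad(0,0,3),\quad(2,0,4),\quad(0,6,0),\quad(1,7,0),\quad(22,0,0).
\]
It has unimodular edges and presents $\Lambda$. The edges $[A_1,B_1]$ and $[A_2,B_2]$ have lattice lengths $w_1=3$ and $w_2=1$. These two lengths stay fixed as $a$ and $b$ grow.
\end{example}

\subsection{Making the edges unimodular}

\begin{proof}[Proof of Theorem~\ref{thm:precise}]
Let $\Sigma$ be the interior of the cone spanned by $c_0,\ldots,c_n$, and let
\[
\Omega=\{y\in\Lambda\otimes\RR\mid y^2>0,\ y\cdot h>0,\ y\cdot c_i>0\text{ for all }i\}.
\]
Since $\Omega$ is an open neighborhood of $h$, the open set $\Omega\cap(h-\Sigma)$ contains a closed ball $\mathcal B$ of positive radius. We will choose $a\in r\mathcal B$ and $b\in s\mathcal B$ for large $r$ and $s$. The numbers
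\[
\frac{a\cdot c_i}{r},\quad\frac{b\cdot c_i}{s},\quad\frac{a\cdot b}{rs},\quad\frac{a^2}{r^2},\quad\frac{b^2}{s^2}
\]
then lie in a compact subset of $(0,\infty)$ that depends only on $\mathcal B$ and the chain. In particular, \eqref{eq:positive} holds. Any coset of a finite-index sublattice of $\Lambda$ meets all sufficiently large multiples of $\mathcal B$, so we may impose congruences on $\alpha$ and $\beta$.

Choose $\alpha$ with $\alpha_i\equiv1$ modulo $x_0x_1\cdots x_n$ for all $i$, and with $a\in r\mathcal B$ for a large $r$. Then $v_b\times v_i$ is primitive. By \eqref{eq:heights} and \eqref{eq:wronskian}, the integers
\[
\delta_i=x_{i-1}\alpha_i-x_i\alpha_{i-1}
\]
are positive, and they do not depend on $\beta$. We must choose $\beta$ so that, for every prime $p$,
\begin{enumerate}[(i)]
\item $\beta_i\not\equiv0\pmod p$ whenever $p$ divides $x_i$, and
\item $v_{i-1}$ and $v_i$ are linearly independent modulo $p$, for $1\le i\le n$.
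\end{enumerate}
Both conditions are automatic unless $p$ divides $x_0\cdots x_n\delta_1\cdots\delta_n$.

For each of the finitely many remaining primes, choose the residues of $\beta_0,\beta_1,\ldots,\beta_n$ in turn. Condition (i) excludes at most one value of $\beta_i$. So does condition (ii), because $(x_{i-1},\alpha_{i-1})$ and $(x_i,\alpha_i)$ are both nonzero modulo $p$. A choice therefore exists if $p\ge3$, and also if $p=2$ and $x_i$ is odd. If $p=2$ and $x_i$ is even, then $\alpha_i$ is odd, and $x_{i-1}$ is odd by Lemma~\ref{lem:chain}(4). In this case $\delta_i$ is odd, so (ii) excludes nothing and a choice again exists.

By the Chinese remainder theorem, there is $\beta$ satisfying (i) and (ii) with $b\in s\mathcal B$ for a large $s$. By Proposition~\ref{prop:wedge}, the resulting polytope $P$ has unimodular edges and presents $\Lambda$. The normals $v_a,v_b,v_0$ at the vertex $A_0$ form a basis, since $x_0=1$. The edges at $A_0$ have lengths $a\cdot b$, $a\cdot c_0$, $b\cdot c_0$. Hence $P$ is admissible once $r$ and $s$ are large.

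We have $h\in r^{-1}a+\Sigma$. Thus $h$ lies in the interior of the cone spanned by $a,b,c_0,\ldots,c_n$, and is a positive combination of these vectors. It pairs positively with each of them. This is the assumption of Corollary~\ref{cor:ample}(1).

Finally, the area of a facet is at least the length of an edge times the lattice distance from that edge to a vertex of the facet. Since $F_a\cap F_i$ is unimodular, the second coordinate measures lattice distance from this edge within $F_i$. By \eqref{eq:heights},
\[
\area(F_i)\ge(a\cdot c_i)(b\cdot c_0),\quad \area(F_a)\ge(a\cdot b)(a\cdot c_0),\quad\area(F_b)\ge(a\cdot b)(b\cdot c_0).
\]
These lower bounds have orders $rs$, $r^2s$, and $rs^2$. The corresponding numbers $d_F\cdot\sum_Gd_G$ are $O(r+s)$, $O(r^2+rs)$, and $O(s^2+rs)$. The assumption of Corollary~\ref{cor:ample}(2) therefore holds as soon as $r$ and $s$ both exceed a constant depending only on $\mathcal B$ and the chain.
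\end{proof}

\section{Realizable lattices}\label{sec:realizable}

We return to the notation of Section~\ref{sec:surfaces}, with $P$ given by Theorem~\ref{thm:precise}. In view of Proposition~\ref{prop:primitive} and Corollary~\ref{cor:ample}, it remains to find members of the family with geometric Picard number $n$.

Fix distinct primes $p$ and $\ell$. On $W^\circ[1/\ell]$, there is an orthogonal decomposition of lisse sheaves
\[
R^2\pi_*\QQ_\ell(1)=(\Lambda\otimes\QQ_\ell)\oplus V,
\]
where the first summand is constant. The sheaf $V$ has rank $N=b_2(S_f)-n$ and carries a nondegenerate symmetric pairing.

\subsection{Point counts and monodromy}\label{sec:monodromy}
Let $\Gamma_p\subseteq\mathrm O(V)$ be the image of $\pi_1(W^\circ_{\FF_p})$.

\begin{theorem}\label{thm:monodromy}
We have $N\ge2$, and the Zariski closure of $\Gamma_p$ contains $\mathrm{SO}(V)$.
\end{theorem}

For a power $q$ of $p$ and $f\in W^\circ(\FF_q)$, let $\tau(f)$ be the trace of the geometric Frobenius of $\FF_q$ on $V_f$. The surface $S_f$ is geometrically simply connected, so
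\begin{equation}\label{eq:count}
\#S_f(\FF_q)=1+q\big(n+\tau(f)\big)+q^2 .
\end{equation}
Thus $\tau(f)$ is rational. By Deligne's theorem, $V$ is pure of weight $0$, so $|\tau(f)|\le N$.

\begin{lemma}\label{lem:moments}
Let $Q$ be a real polynomial of degree at most $120$ that is nonnegative on $\RR$, and let $\gamma$ be a standard Gaussian random variable. Then
\[
\limsup_{q\to\infty}\ \frac1{\#W^\circ(\FF_q)}\sum_{f\in W^\circ(\FF_q)}Q(\tau(f))\le\EE\,Q(\gamma).
\]
\end{lemma}

\begin{proof}
For $f\in W(\FF_q)$, let $z(f)$ be the number of zeros of $f$ in $T(\FF_q)$, and put
\[
\zeta(f)=\frac1q\Big(z(f)-\frac{(q-1)^3}{q}\Big).
\]
Since $P$ contains $120\Delta$, any $120$ distinct points of $T(\FF_q)$ impose independent linear conditions on $f$. For uniformly random $f\in W(\FF_q)$, the events $f(t)=0$ therefore have probability $1/q$, and any $120$ of them are independent. The first $120$ moments of $\zeta$ are thus the same as if all the events were independent. In the independent case the mean is $0$, and for $j\ge2$ the $j$-th cumulant is $(q-1)^3q^{-j}(q^{-1}+O(q^{-2}))$. This tends to $1$ for $j=2$ and to $0$ for $j\ge3$. Hence the average of $Q(\zeta)$ over $W(\FF_q)$ tends to $\EE\,Q(\gamma)$.

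For $f\in W^\circ(\FF_q)$, the boundary of $S_f$ consists of $n+3$ smooth geometrically connected curves, whose genera and intersection numbers do not depend on $f$. By Weil's bound, it has $(n+3)q+O(q^{1/2})$ rational points. Comparing with \eqref{eq:count}, we get
\[
z(f)=q^2-3q+q\tau(f)+O(q^{1/2}),\qquad\text{and hence}\qquad\zeta(f)=\tau(f)+O(q^{-1/2}),
\]
uniformly in $f$. The lemma follows, since $\tau$ is bounded, $Q$ is nonnegative, and $\#W^\circ(\FF_q)/\#W(\FF_q)$ tends to $1$.
\end{proof}

The second half of the next proof is Larsen's alternative, as used in \cite{Katz}.

\begin{proof}[Proof of Theorem~\ref{thm:monodromy}]
We first show that $\Gamma_p$ is infinite. If not, every $\tau(f)$ is a sum of roots of unity. Being rational, it is an integer. Let $R(x)$ be the Taylor polynomial of degree $120$ of $\cos(2\pi x)$ at $0$. Since $120$ is divisible by $4$, we have $R(x)\ge\cos(2\pi x)$ for all real $x$. Thus $Q=(1+R)/2$ is nonnegative on $\RR$ and at least $1$ on $\ZZ$. On the other hand,
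\[
\EE\,R(\gamma)=\sum_{j=0}^{60}\frac{(-2\pi^2)^j}{j!}\le e^{-2\pi^2}+\frac{(2\pi^2)^{61}}{61!}\le e^{-2\pi^2}+\Big(\frac{2\pi^2e}{61}\Big)^{61}<1 .
\]
So $\EE\,Q(\gamma)<1$, contradicting Lemma~\ref{lem:moments}. Therefore $\Gamma_p$ is infinite, and in particular $N\ge2$.

Extend scalars to $\overline{\QQ}_\ell$, and let $\Gamma_0\subseteq\Gamma_p$ be the geometric monodromy group. It acts semisimply on the tensor powers of $V$ \cite[Th\'eor\`eme 3.4.1(iii)]{Deligne}. Let $m$ be the dimension of its invariants in $V^{\otimes4}$. The top compactly supported cohomology of $V^{\otimes4}$ has dimension $m$ and is pure of weight $2\dim W_{\FF_p}$. The other cohomology groups have smaller weights \cite[Th\'eor\`eme 3.3.1]{Deligne}. By the trace formula, there are complex numbers $\omega_1,\ldots,\omega_m$ of absolute value $1$ such that
\[
\frac1{\#W^\circ(\FF_q)}\sum_{f\in W^\circ(\FF_q)}\tau(f)^4=\omega_1^r+\cdots+\omega_m^r+O(q^{-1/2})\qquad\text{for $q=p^r$.}
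\]
The $\omega_j^r$ are simultaneously arbitrarily close to $1$ for suitable large $r$. Lemma~\ref{lem:moments} thus gives $m\le\EE\,\gamma^4=3$.

Since $V$ is self-dual, $m$ is the dimension of $\operatorname{End}_{\Gamma_0}(V\otimes V)$. Now $V\otimes V$ is the direct sum of three nonzero subrepresentations: the trivial one, the traceless symmetric tensors, and $\bigwedge^2V\simeq\mathfrak{so}(V)$. As $m\le3$, each of them is irreducible. The Lie algebra of the Zariski closure of $\Gamma_p$ is a subrepresentation of $\mathfrak{so}(V)$. It is nonzero because $\Gamma_p$ is infinite, so it is all of $\mathfrak{so}(V)$.
\end{proof}

\subsection{Lattices realizable over $\QQ$ and $\FF_p(t)$}
We specialize as in Terasoma's construction of complete intersections over $\QQ$ \cite{Terasoma}. The tool is Serre's form of Hilbert's irreducibility theorem \cite[Section 10.6]{SerreMW}:
\begin{quote}
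\emph{Let $Y$ be a nonempty open subset of an affine space over a Hilbertian field $k_0$, and let $\pi_1(Y)\to\Gamma$ be a continuous surjection onto a closed subgroup of $\mathrm{GL}_N(\ZZ_\ell)$. Then there is $y\in Y(k_0)$ such that the induced map from the absolute Galois group of $k_0$ to $\Gamma$ is surjective.}
\end{quote}
Indeed, the Frattini subgroup $\Phi$ of $\Gamma$ is open, and it suffices to apply the Hilbert property to the connected \'etale cover with group $\Gamma/\Phi$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The field $k$ contains a field $k_0$ isomorphic to $\QQ$ or to $\FF_p(t)$. Both are Hilbertian. It is enough to construct $S$ over $k_0$.

Let $\Gamma\subseteq\mathrm O(V)$ be the image of $\pi_1(W^\circ_{k_0})$. If $k_0=\FF_p(t)$, then $\Gamma=\Gamma_p$, because connected covers of $W^\circ_{\FF_p}$ stay connected over a purely transcendental extension. If $k_0=\QQ$, then $\pi_1(W^\circ_\QQ)$ surjects onto $\pi_1(W^\circ[1/\ell])$, because $W^\circ$ is normal. Hence $\Gamma$ contains a conjugate of $\Gamma_p$. In either case, the Zariski closure of $\Gamma$ contains $\mathrm{SO}(V)$ by Theorem~\ref{thm:monodromy}. The same is then true of every open subgroup of $\Gamma$. Since $N\ge2$, no open subgroup fixes a nonzero vector of $V$.

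Choose $f\in W^\circ(k_0)$ such that the Galois group of $k_0$ surjects onto $\Gamma$, and let $S=S_f$. Every divisor on $S_{\overline k_0}$ is defined over a finite extension of $k_0$. The component of its cycle class in $V_f$ is therefore fixed by an open subgroup of $\Gamma$, and so vanishes. The cycle class map is injective on the N\'eron--Severi group tensored with $\QQ_\ell$. Thus $\Pic(S_{\overline k_0})$ has rank $n$, and it equals $\Lambda$ by Proposition~\ref{prop:primitive}.

Since $\Lambda$ is nondegenerate and is generated by the curves $D_F$, which are defined over $k_0$, it also equals $\Num(S_{\overline k_0})$ and $\Pic(S)$. The remaining assertions follow from Proposition~\ref{prop:primitive}, Corollary~\ref{cor:ample}, and Theorem~\ref{thm:precise}.
\end{proof}

\subsection{Lattices realizable over $\overline{\FF}_p$}
Over a finite field, the outcome depends on the parity of $N$. This parity turns out to be determined by the lattice.

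\begin{lemma}\label{lem:parity}
Let $S$ be a smooth projective surface over an algebraically closed field, and let $n$ be the rank of $\Num(S)$. Then $b_2(S)-n$ is congruent modulo $2$ to the $2$-corank of $\Num(S)$.
\end{lemma}

\begin{proof}
Noether's formula $K_S^2+2-2b_1+b_2=12\chi(\OO_S)$ shows that $b_2\equiv K_S^2$ modulo $2$. By Riemann--Roch, $K_S\cdot y\equiv y^2$ for every class $y$. The form on $\Num(S)\otimes\FF_2$ is an orthogonal sum of its radical, some nondegenerate alternating planes, and some number $j$ of nondegenerate lines. The congruence forces $K_S$ to have zero component in each plane and nonzero component in each line. Thus $K_S^2\equiv j$, and $j$ has the parity of the rank of the form.
\end{proof}

The passage from large monodromy to small Picard numbers over finite fields follows \cite{dJK}.

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
We prove (1). Lemma~\ref{lem:parity}, applied to the surface of Theorem~\ref{thm:main}, shows that $N$ is even. Only finitely many roots of unity have degree at most $N$ over $\QQ_\ell$. Let $e$ be a common multiple of their orders. Since $N$ is even, a general element of $\mathrm{SO}(V)$ has no eigenvalue that is an $e$-th root of unity. By Theorem~\ref{thm:monodromy}, the set
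\[
\{g\in\Gamma_p\mid\det(g^e-1)\ne0\}
\]
is therefore nonempty. It is open and stable under conjugation. By the Chebotarev density theorem \cite{SerreZeta}, it contains the Frobenius element of a closed point $f$ of $W^\circ_{\FF_p}$.

No eigenvalue of this element is a root of unity, so no positive power of it fixes a nonzero vector of $V_f$. As before, every divisor on $S_f$ over $\overline{\FF}_p$ has its cycle class in $\Lambda\otimes\QQ_\ell$. We conclude by Proposition~\ref{prop:primitive} and Corollary~\ref{cor:ample}.

We prove (2). Choose a model of $S$ over a finite field. By Poincar\'e duality, the multiset of Frobenius eigenvalues on $\H^2(S,\QQ_\ell(1))$ is stable under inversion. The number of eigenvalues that are not roots of unity is therefore even. The Tate conjecture for divisors implies that exactly $n$ eigenvalues, counted with multiplicity, are roots of unity \cite[Section 2]{Tate}. Thus $b_2(S)-n$ is even, and Lemma~\ref{lem:parity} applies.
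\end{proof}

\begin{example}
Let $\Lambda$ have rank one, with a generator of square $d>0$. It is a Picard lattice over $\overline{\FF}_p(t)$ for every $d$, and over $\overline{\FF}_p$ for every odd $d$. A surface over $\overline{\FF}_p$ with this N\'eron--Severi lattice and $d$ even would be a counterexample to the Tate conjecture.
\end{example}

The construction prescribes one ample class, but it does not determine the ample cone. Nor does it control the finite field in Theorem~\ref{thm:finite}. We leave two questions.

\begin{question}
Let $h_1,\ldots,h_m$ be vectors in a hyperbolic lattice $\Lambda$ with $h_i\cdot h_j>0$ for all $i$ and $j$. Is there a smooth complex projective surface with N\'eron--Severi lattice $\Lambda$ on which all the $h_i$ are ample?
\end{question}

\begin{question}
Can the surface in Theorem~\ref{thm:finite}(1) always be defined over $\FF_p$?
\end{question}

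\end{document}
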